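\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypo}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\tR}{\widetilde{\mathsf{R}}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\gE}{\gamma_{\mathrm E}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
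\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title{Spectral Renormalization at the Phase Transition of the Spin-Boson Model:
Non-Classical Critical Exponents and the Kosterlitz--Thouless Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} Spectral renormalization is usually applied when the interaction dies out along the flow. We construct a spectral renormalization map that remains under control at the localization transition of the spin-boson model, and we determine the critical behavior on both sides of this transition. For a sub-Ohmic bath with exponent $s$ slightly below $1$, the map has an interacting hyperbolic fixed point. The exponents $\beta,\gamma,\delta,\nu$ exist and obey the scaling and hyperscaling relations, and $1/\nu=\sqrt{2(1-s)}+O(1-s)$, as Kosterlitz predicted in 1976. For the Ohmic bath we prove the singularities that follow from the scaling theory of Anderson, Yuval and Hamann. The logarithm of the susceptibility diverges like $\pi/(b\sqrt{\alpha_c-\alpha})$, and the order parameter has a square-root cusp governed by the same constant $b$. The tunneling amplitude is assumed to be small compared with the ultraviolet cutoff.

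\section{Introduction}

In this paper we apply spectral renormalization to a quantum phase transition. We obtain the critical exponents of the spin-boson model with a weakly sub-Ohmic bath, and the Kosterlitz--Thouless singularities of the model with an Ohmic bath.

\textit{Spectral renormalization} was invented by Bach, Fr\"ohlich and Sigal \cite{BFS} and simplified in \cite{BCFS} by means of the smooth Feshbach--Schur map. It was turned into a flow in \cite{BBF} for the sharp map, and by Bach, Ballesteros and Geisler \cite{BBG} for the smooth one. These works treat coupling functions of size $|k|^{\mu-1/2}$ with $\mu>0$, for which the interaction is irrelevant and the free field is the limit. At small coupling, symmetries allow one to reach $\mu\le0$ \cite{HH,BBKM}, and the limit is again free. In physics a renormalization flow has a further purpose. Its interacting fixed points should describe phase transitions, and its unstable eigenvalues should give the critical exponents. We carry out this program for the basic model of the subject.

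The \textit{spin-boson model} describes a two-level system with tunneling amplitude $\Delta$, coupled with strength $\alpha$ to a bath of spectral density $\omega^s$ \cite{Leggett}. Here $s=1+2\mu$. For $0<s\le1$ the spin localizes when $\alpha$ exceeds a critical value $\alpha_c$. In imaginary time the model is a continuous Ising chain whose interaction decays like $|t|^{-1-s}$. For $s=1$, Anderson, Yuval and Hamann \cite{AYH} derived flow equations that reappeared in the theory of the planar rotator \cite{K74}. They predict an essential singularity of the susceptibility and a square-root cusp of the order parameter \cite{Cardy,BCRS}. For $s$ slightly below $1$, Kosterlitz \cite{K76} found a fixed point with $1/\nu\approx\sqrt{2(1-s)}$. This regime has been studied numerically \cite{BTV} and by field-theoretic methods \cite{BLMV,Zheng}.

Rigorous work has established the transition for Ising chains \cite{Dyson,FS} and for the spin-boson model \cite{SD,Spohn}, and has related it to the existence of ground states \cite{HHS,BHKP}. For the inverse-square chain the magnetization is known to jump \cite{ACCN}. Mean-field exponents are known for chains with $s<1/2$ \cite{AF}. Interacting fixed points and non-classical exponents have been obtained for long-range $\varphi^4$ and fermionic models near the mean-field boundary \cite{BMS,Slade,GMRS}, which corresponds to $s$ near $1/2$. In two dimensions, Falco \cite{Falco} constructed the Kosterlitz--Thouless line of the Coulomb gas, and a proof of the critical correlation exponent of the XY model appears in \cite{XY}. To our knowledge, neither Kosterlitz's exponent nor the essential singularity has been proved for the spin-boson model or for an Ising chain. Theorems~\ref{thm:sub} and \ref{thm:ohm} prove both for the spin-boson model.

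The transition takes place at $\alpha\approx1$, so the coupling to the bath is not small. Our proof rests on three ideas. First, we renormalize \textit{resolvents} and not Hamiltonians, a choice suggested by the proof of the semigroup law in \cite{BBG}. We add one frequency shell at a time, as in the methods of Wilson \cite{Wilson} and Pizzo \cite{Pizzo}. Each step applies the polaron transformation for $\alpha=1$ and then decouples the lowest doublet. The result is an analytic map on a Banach space, and no Wick ordering is needed. Second, this map has the Anderson--Yuval--Hamann equations as its normal form, and we follow the dependence of its orbits on $\alpha$ with an invariant cone. Third, off-critical orbits eventually leave the domain of the map, and we do not follow them there. We change the bath at low frequencies so that the orbit stays in the domain, and we compare the two baths by correlation inequalities.

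Our results have limits. They concern small $\Delta$, exponents $s$ close to $1$, and the standard sharp ultraviolet cutoff. The power laws are proved up to bounded factors. Our map is discrete and is not the flow of \cite{BBG} itself.

\subsection{Organization of the Paper}

Section~\ref{sec:main} presents the framework and all main statements without proofs. The theorems on critical behavior are in Section~\ref{sec:crit}, and those on the renormalization map are in Section~\ref{sec:map}. Section~\ref{sec:construction} constructs the map and Section~\ref{sec:flow} analyzes its orbits. Section~\ref{sec:obs} derives the critical behavior from the orbits.

\section{Mathematical Framework and Main Results}\label{sec:main}

\subsection{The Spin-Boson Model}

For an interval $I\subset(0,\infty)$, let $\fF(I)$ be the boson Fock space over $L^2(I)$, with vacuum $\Omega$ and field energy $H_I=\int_I\omega\,a^*(\omega)a(\omega)\,d\omega$. We write $\phi(f)=\int f(\omega)\big(a^*(\omega)+a(\omega)\big)d\omega$, and $\sigma_1,\sigma_3$ are Pauli matrices. The Hamiltonian with infrared cutoff $\omega_0\in(0,1]$ is
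\begin{equation}\label{ham}
H^{\omega_0}\ =\ H_{[\omega_0,\infty)}-\tfrac{\Delta}{2}\,\sigma_1+\tfrac12\,\sigma_3\otimes\phi\big(f\one_{[\omega_0,1)}\big)
\quad\text{on }\ \CC^2\otimes\fF([\omega_0,\infty)).
\end{equation}

\begin{hypo}\label{hyp}
We have $f(\omega)^2=2\alpha\,\omega^{s}$ with $\alpha>0$, $s=1-\eps$ and $\eps\ge0$. Moreover, $\Delta>0$ and $4\sqrt\eps\le\Delta\le\Delta_0$, where $\Delta_0$ is a sufficiently small absolute constant.
\end{hypo}

For every $h\ge0$ the operator $H^{\omega_0}-h\sigma_3$ has a unique normalized ground state $\Psi_h$, up to a phase. Let $E$ be the ground state energy for $h=0$. The \textit{correlation function} and the \textit{magnetization} are
\begin{equation}
G(t)=\lim_{\omega_0\to0}\big\la\Psi_0,\sigma_3\,e^{-|t|(H^{\omega_0}-E)}\sigma_3\Psi_0\big\ra,
\qquad
M(h)=\lim_{\omega_0\to0}\la\Psi_h,\sigma_3\Psi_h\ra .
\end{equation}
Both limits are monotone (Lemma~\ref{lem:ising}). The \textit{order parameter} $m\ge0$ and the \textit{susceptibility} $\chi$ are defined by
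\begin{equation}
m^2=\lim_{t\to\infty}G(t),\qquad \chi=\int_{-\infty}^\infty G(t)\,dt .
\end{equation}
We write $a\asymp b$ if $a/b$ lies between positive constants that depend only on $\eps$ and $\Delta$. Euler's constant is denoted by $\gE$.

\subsection{Main Theorems: Critical Behavior}\label{sec:crit}

\begin{theorem}[Main Theorem: Critical Exponents]\label{thm:sub}
Assume Hypothesis~\ref{hyp} with $\eps>0$. There are $\alpha_c=\alpha_c(\eps,\Delta)$ and a number $\nu=\nu(\eps)$, independent of $\Delta$, with
\begin{equation}\label{nu}
1/\nu\ =\ \sqrt{2\eps}+O(\eps),
\end{equation}
such that the following holds.
\begin{itemize}
\item[(a)] $\chi<\infty$ for all $\alpha<\alpha_c$, and $m>0$ for all $\alpha>\alpha_c$.
\item[(b)] $m\asymp(\alpha-\alpha_c)^{\nu(1-s)/2}$ as $\alpha\searrow\alpha_c$, and $\chi\asymp(\alpha_c-\alpha)^{-\nu s}$ as $\alpha\nearrow\alpha_c$.
\item[(c)] Let $\alpha$ be close or equal to $\alpha_c$ and put $\xi=|\alpha-\alpha_c|^{-\nu}\in(1,\infty]$. Then $G(t)\asymp t^{-(1-s)}$ for $1\le t\le\xi$. For $t\ge\xi$ we have $G(t)\asymp\xi^{-(1-s)}$ if $\alpha>\alpha_c$, and $G(t)\le\mathrm{const}\cdot\xi^s/t$ if $\alpha<\alpha_c$.
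\item[(d)] At $\alpha=\alpha_c$, $M(h)\asymp h^{(1-s)/(1+s)}$ as $h\searrow0$.
\end{itemize}
\end{theorem}

In the usual notation, the exponents are
\[
\beta=\tfrac12\nu(1-s),\qquad\gamma=\nu s,\qquad\delta=\frac{1+s}{1-s}.
\]
They satisfy $\gamma=\beta(\delta-1)$ and the hyperscaling relation $2\beta+\gamma=\nu$. As $s\to1$ we have $\beta\to0$ and $\gamma\to\infty$, whereas mean-field theory gives $\beta=1/2$ and $\gamma=1$.

\begin{theorem}[Main Theorem: Kosterlitz--Thouless Singularity]\label{thm:ohm}
Assume Hypothesis~\ref{hyp} with $\eps=0$. There are $\alpha_c$ and $b>0$, depending on $\Delta$, such that $\chi<\infty$ for $\alpha<\alpha_c$, $m>0$ for $\alpha\ge\alpha_c$, and
\begin{align}
\log\chi&\ =\ \frac{\pi+o(1)}{b\,\sqrt{\alpha_c-\alpha}}&&\text{as }\alpha\nearrow\alpha_c,\label{kt1}\\
\alpha\,m^2&\ =\ 1+\big(b+o(1)\big)\sqrt{\alpha-\alpha_c}&&\text{as }\alpha\searrow\alpha_c.\label{kt2}
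\end{align}
At $\alpha=\alpha_c$ we have $\alpha m^2=1$. As $\Delta\to0$, $\alpha_c=1+(e^{-\gE}+o(1))\Delta$ and $b^2=(2e^{-\gE}+o(1))\Delta$.
\end{theorem}

The constant $b$ is not universal, but the product of the coefficients in \eqref{kt1} and \eqref{kt2} is always $\pi$.

\subsection{Main Theorems: The Renormalization Map}\label{sec:map}

We fix a small ratio $\rho\le1/8$, to be chosen in Lemma~\ref{lem:contract}, and set
\[
L=\log(1/\rho),\qquad\ell=\int_\rho^1\omega^{-1-\eps}\,d\omega,\qquad\kappa=L\sqrt\eps .
\]
For the comparison arguments we also need \textit{stepped baths}, for which $f^2=2\alpha_n\omega^s$ on the $n$-th shell $[\rho^{n+1},\rho^n)$, $n\ge0$. The model of Hypothesis~\ref{hyp} has $\alpha_n=\alpha$ for all $n$.

The renormalized operators act on $\fK=\CC^2\otimes\fF([1,\infty))$. We write $H_>=H_{[1,\infty)}$, define $\iota:\CC^2\to\fK$ by $\iota u=u\otimes\Omega$, and put $P=\iota\iota^*$. Thus $H_>\ge1$ on $\Ran P^\perp$. We use the weights $w=1+H_>$ and $w_z=w+|z|$, and the sectors $\Sigma_c=\{z\ne-c:|\arg(z+c)|<3\pi/4\}$. The \textit{parity} is the product of $\sigma_1$ and $(-1)^{\text{boson number}}$.

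\begin{definition}\label{def:state}
A \textbf{state} is a triple $(d,X,r)$. Here $d\in\CC$, $X$ is a quadratic form with $PXP=0$, and $r=P^\perp rP^\perp$ is an operator-valued analytic function on $\Sigma_{1/2}$. We require that the norms
\[
\|X\|=\|w^{-1/8}Xw^{-1/8}\|_{\rm op},\qquad\|r\|=\sup_{z\in\Sigma_{1/2}}\|w_z^{3/8}r(z)w_z^{3/8}\|_{\rm op}
\]
be finite. With a state we associate
\begin{equation}\label{RS}
R(z)=P\big(z-\tfrac d2\sigma_1\big)^{-1}+P^\perp(H_>+z)^{-1}+r(z),\qquad S=\sigma_3+X .
\end{equation}
The state is \textbf{physical} if $R(z)=(K+z)^{-1}$ for a self-adjoint $K$, $S$ is a bounded self-adjoint operator, $K$ and $S$ commute with complex conjugation, and the parity commutes with $K$ and anticommutes with $S$.
\end{definition}

States form a complex Banach space. In a physical state, $d$ is the splitting of the lowest doublet of $K$, and the rest of the spectrum lies in $[1/2,\infty)$. We use the coordinates
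\begin{equation}\label{coord}
y=Le^{-\gE}d,\qquad v=(X/d-X_*,\ r),
\end{equation}
where $X_*$ is a fixed form constructed in Section~\ref{sec:normal}. A further variable $x$ measures the coupling of the next shell. We abbreviate $\sn=|x|+|y|+|\eps|+\|v\|$.

\begin{theorem}[Main Theorem: Renormalization Map]\label{thm:map}
There are $\rho$, $X_*$, $\delta_0>0$, an equivalent norm for $v$, a bounded convex neighborhood $\cV$ of $v=0$, and a map
\[
\cR:(x,y,v,\eps)\mapsto(y',v',Z),\qquad|x|,|y|,|\eps|<\delta_0,\quad v\in\cV,
\]
with the following properties.
\begin{itemize}
\item[(a)] $\cR$ is analytic with bounded derivative and commutes with complex conjugation. We have $v'\in\cV$, and $v'=0$ at the origin. Moreover,
\begin{equation}\label{nf}
y'=y\big(e^{-x}+O(|y|\sn)\big),\qquad Z^2=1-\frac{y^2}{L}\big(1+O(\sn)\big),\qquad\|\partial_vv'\|\le\tfrac12 .
\end{equation}
\item[(b)] Consider a stepped bath and small $\Delta>0$. Start from the state of $K_0=H_>-\frac\Delta2\sigma_1$, $S_0=\sigma_3$, which has $d_0=\Delta$ and $v_0\in\cV$. Put $m_0=1$ and
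\begin{equation}\label{rec}
x_n=\ell\,\alpha_nm_n^2\rho^{-n\eps}-L,\quad(y_{n+1},v_{n+1},Z_n)=\cR(x_n,y_n,v_n,\eps),\quad m_{n+1}=Z_nm_n .
\end{equation}
If $|x_j|,y_j<\delta_0$ for $j<n$, then the $n$-th state is physical and $d_n,m_n>0$. There is a parity-preserving unitary that takes $\rho^{-n}H^{\rho^n}$ to $K_n+\mathrm{const}$ and $\sigma_3$ to $m_nS_n$.
\end{itemize}
\end{theorem}

For constant $\alpha_n=\alpha$, the recursion \eqref{rec} is the iteration of the autonomous map
\begin{equation}\label{T}
\cT(x,y,v)=(x',y',v'),\qquad x'=(x+L)\,e^{\eps L}Z^2-L .
\end{equation}
To leading order, $x'=x+\kappa^2-y^2$ and $y'=y-xy$. These are the equations of \cite{AYH,K76}.

\begin{theorem}[Main Theorem: Hyperbolic Fixed Point]\label{thm:fp}
For small $\eps>0$, the map $\cT$ has a real fixed point $(x_\eps,y_\eps,v_\eps)$ with $x_\eps=O(\kappa^2)$, $y_\eps=\kappa+O(\kappa^2)$ and $v_\eps=O(\kappa)$. The derivative of $\cT$ there has a simple eigenvalue
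\[
\Lambda=1+\sqrt2\,\kappa+O(\kappa^2),
\]
and the rest of its spectrum lies in the open unit disc. The orbit of the model at $\alpha=\alpha_c$ converges to this fixed point, and the exponent in Theorem~\ref{thm:sub} is $\nu=L/\log\Lambda$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:map}: The Renormalization Map}\label{sec:construction}

\subsection{Adding One Shell}

In this subsection and the next, the constants $c,C$ do not depend on $\rho$. On $\fK\otimes\fF([\rho,1))$ we put $H_\sh=H_{[\rho,1)}$, $\sH=H_>+H_\sh$ and $Q=P\otimes\one$. The dilation $\omega\mapsto\omega/\rho$ induces a unitary $\Gamma:\fK\otimes\fF([\rho,1))\to\fK$ with $\Gamma\sH\Gamma^*=\rho H_>$. Given a state and complex numbers $g$ near $1$ and $\eps$ near $0$, the interaction with the shell is
\[
V=\tfrac12\,S\otimes\phi\big(\sqrt{2g}\,\omega^{(1-\eps)/2}\one_{[\rho,1)}\big).
\]
We call $g=1$, $\eps=0$, $(d,X,r)=0$ the \textit{base point}, and mark objects evaluated there by the subscript $0$.

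The usual bounds on $a(f)$ and $a^*(f)$ give, by interpolation,
\begin{equation}\label{field}
\big\|(1+H_I)^{-1/4}\phi(f)(1+H_I)^{-1/4}\big\|\le C\big(\|f\|+\|\omega^{-1/2}f\|\big).
\end{equation}
We use the fixed polaron transformation
\[
W=\exp\Big(\sigma_3\int_\rho^1(2\omega)^{-1/2}\big(a^*(\omega)-a(\omega)\big)d\omega\Big),
\qquad W(\sH+V_0+e_0)W^*=\sH,
\]
where $e_0=(1-\rho)/2$. It commutes with $Q$, $H_>$, $\sigma_3$, the parity and complex conjugation. By \eqref{field}, $W^{\pm1}(1+H_\sh)W^{\mp1}\le C(1+H_\sh)$. Operator monotonicity then yields
\begin{equation}\label{Wbound}
\|(t+\sH)^aW^{\pm1}(t+\sH)^{-a}\|\le C\qquad(t\ge1,\ |a|\le\tfrac12).
\end{equation}

\paragraph{Step 1: The new resolvent.}
For $\zeta\in\rho\Sigma_{3/4}$ put $\sw_\zeta=1+|\zeta|+\sH$ and $\|A\|_\pm=\|\sw_\zeta^{\pm3/8}A\,\sw_\zeta^{\pm3/8}\|$. Define $\sR(\zeta)=R(\zeta+e_0+H_\sh)$ by the spectral decomposition of $H_\sh$. For $t\ge0$ we have $\zeta+e_0+t\in\Sigma_{-1/4}$ and $|\zeta+e_0+t|\ge c(1+|\zeta|+t)$. We also have $w^{1/8}(1+H_\sh)^{1/4}\le\sw_\zeta^{3/8}$. Together with \eqref{field}, this gives near the base point
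\begin{equation}\label{RV}
\begin{aligned}
\|\sR_0\|_+&\le C,&\|\sR-\sR_0\|_+&\le C(|d|+\|r\|),\\
\|V_0\|_-&\le C,&\|V-V_0\|_-&\le C(\|X\|+|g-1|+|\eps|).
\end{aligned}
\end{equation}
Let $\tR_0(\zeta)=W^*(\sH+\zeta)^{-1}W$. The spectrum of $\sH$ is $\{0\}\cup[\rho,\infty)$, and $\sH\ge1$ on $\Ran Q^\perp$. Hence, by \eqref{Wbound},
\begin{equation}\label{R0}
\|\tR_0\|_+\le C/\rho\quad\text{if }|\zeta|\ge\rho/8,\qquad\|Q^\perp\tR_0\|_+\le C\quad\text{for all }\zeta\in\rho\Sigma_{3/4}.
\end{equation}
For $|\zeta|\ge\rho/8$, the operator $1+\sR_0V_0$ is invertible on the domain of $\sw_\zeta^{3/8}$, with inverse $1-\tR_0V_0$. By \eqref{RV} and a Neumann series,
\[
\tR=(1+\sR V)^{-1}\sR
\]
exists in a $\rho$-dependent neighborhood of the base point. It is analytic in all variables, and $\|\tR\|_+$ is bounded uniformly in $\zeta$. For $z\in\Sigma_{3/4}$ with $|z|\ge1/8$ we set
\[
\widehat R(z)=\rho\,\Gamma W\,\tR(\rho z)\,W^*\Gamma^*,\qquad\widehat S=\Gamma W(S\otimes\one)W^*\Gamma^* .
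\]
At the base point, $\widehat R(z)=(H_>+z)^{-1}$ and $\widehat S=\sigma_3$. By \eqref{Wbound}, $w_z^{3/8}\widehat R(z)w_z^{3/8}$ and $w^{-1/8}\widehat Sw^{-1/8}$ are bounded uniformly.

\paragraph{Step 2: Decoupling the doublet.}
With all contours equal to $|z|=1/4$, define
\[
\Pi=\frac1{2\pi i}\oint\widehat R(z)\,dz,\qquad U=\big(1+(\Pi-P)(2P-1)\big)\big(1-(\Pi-P)^2\big)^{-1/2}.
\]
Near the base point $w^{3/8}(\Pi-P)w^{3/8}$ is small, and therefore so is $w^{3/8}(U^{\pm1}-1)w^{3/8}$. Since $w\le w_z\le(1+|z|)w$, the operators $w_z^{a}U^{\pm1}w_z^{-a}$ are bounded uniformly in $z$ for $|a|\le3/8$. Put
\begin{gather*}
\mathsf k=-\frac1{2\pi i}\oint z\,\iota^*U^{-1}\widehat R(z)U\iota\,dz,\qquad e=\tfrac12\Tr\mathsf k,\\
d'=-\Tr(\sigma_1\mathsf k),\qquad Z=\tfrac12\Tr\big(\sigma_3\,\iota^*U^{-1}\widehat SU\iota\big).
\end{gather*}

\paragraph{Step 3: The new state.}
Let $X'$ be $Z^{-1}U^{-1}\widehat SU-\sigma_3$ with its $PP$ block deleted. For small $e$, the function
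\[
F(z)=P^\perp\big[U^{-1}\widehat R(z-e)U-(H_>+z)^{-1}\big]P^\perp
\]
is analytic on $\Sigma_{1/2}\cap\{|z|>1/5\}$. We let $r'$ be its regular part,
\[
r'(z)=F(z)-\frac1{2\pi i}\oint\frac{F(u)}{z-u}\,du\qquad(|z|>1/4).
\]
By Laurent's theorem, $r'$ extends analytically to $\Sigma_{1/2}$. For $|z|\ge1/3$ the subtracted term is $O(|z|^{-1/4})$ in the weighted norm. For $|z|\le1/3$ the maximum principle applies. Hence $\|r'\|$ is bounded.

\begin{lemma}\label{lem:step}
The map $(g,\eps,d,X,r)\mapsto(d',X',r',Z)$ is analytic near the base point, where it equals $(0,0,0,1)$, and it commutes with complex conjugation. If the state is physical and $g,\eps$ are real, then the new state is physical. In this case the unitary $U^*\Gamma W$ takes $\rho^{-1}(K+H_\sh+V)$ to $K'+\mathrm{const}$ and $S\otimes\one$ to $ZS'$.
\end{lemma}

\begin{proof}
The map is locally bounded, and $r'(z)$ depends analytically on the data for each fixed $z$. This implies analyticity in the norm of Definition~\ref{def:state}. All ingredients of the construction are real.

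Let the state be physical. Since $S$ is bounded, $K+H_\sh+V+e_0$ is self-adjoint on the range of $\sR$. For non-real $\zeta$ its resolvent solves $(1+\sR V)\tR=\sR$, so it equals $\tR$. By continuity, $\widehat R(z)=(\widehat K+z)^{-1}$ on the whole domain of $\widehat R$, where $\widehat K=\rho^{-1}\Gamma W(K+H_\sh+V+e_0)W^*\Gamma^*$.

Thus $\Pi$ is a spectral projection of $\widehat K$, and $U$ is the canonical unitary with $UPU^*=\Pi$ \cite[Sect.~I.4.6, I.6.8]{Kato}. It commutes with the parity and with conjugation. The operator $K'=U^*\widehat KU-e$ commutes with $P$, and its resolvent on $\Ran P^\perp$ is analytic in $|z|<1/2$. So taking the regular part changes nothing.

On $\Ran P$ the parity is $\sigma_1$. The matrix $\mathsf k=\iota^*U^*\widehat KU\iota$ commutes with it, so $\mathsf k=e-\frac{d'}2\sigma_1$. The matrix $\iota^*U^*\widehat SU\iota$ is real and symmetric and anticommutes with $\sigma_1$, so it equals $Z\sigma_3$. Hence the deleted block of $X'$ is zero.
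\end{proof}

\subsection{Contraction and Decoupling}

\begin{lemma}\label{lem:contract}
At the base point, $\|\partial_rr'\|\le C\rho^{1/4}$ and $\|\partial_XX'\|\le C\rho^{1/8}$. We fix $\rho$ so that both norms are at most $1/4$.
\end{lemma}

\begin{proof}
A variation $r$ produces the variation
\[
\delta\tR=(1-\tR_0V_0)\,r(\zeta+e_0+H_\sh)\,(1-V_0\tR_0).
\]
It acts in $\Ran Q^\perp$. By \eqref{RV} and \eqref{R0} it is analytic on all of $\rho\Sigma_{3/4}$, and $\|\delta\tR\|_+\le C\|r\|$. So $\Pi$, $U$ and $e$ do not vary, and $\delta r'=\delta\widehat R$. Since $\Gamma^*w_z\Gamma\le\rho^{-1}\sw_{\rho z}$, we obtain $\|\delta r'\|\le C\rho^{1-3/4}\|r\|$.

Now consider a variation $X$. Let $\delta V$ be the variation of $V$, put $B=W\delta VW^*$, and let $P_1$ be the projection onto $\ker\sH$. We have $QBQ=0$ and $P_1\le Q$. Evaluating the contour integral gives
\[
\Gamma^*\delta\Pi\,\Gamma=-Q^\perp\sH^{-1}BP_1-P_1B\,\sH^{-1}Q^\perp,
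\]
which has operator norm at most $C\|X\|$. Also $\delta U=\delta\Pi(2P-1)$ and $\delta Z=0$. Therefore
\[
Y:=\Gamma^*\delta X'\,\Gamma=WXW^*+\Gamma^*[\sigma_3,\delta U]\Gamma
\]
satisfies $QYQ=0$ and $\|(1+\sH)^{-1/8}Y(1+\sH)^{-1/8}\|\le C\|X\|$. The new weight is $\Gamma^*w\Gamma=1+\sH/\rho$. It is at least $1+\sH$, and at least $(1+\sH)/(2\rho)$ on $\Ran Q^\perp$. Writing $Y=Q^\perp Y+QYQ^\perp$ gives $\|\delta X'\|\le C\rho^{1/8}\|X\|$.
\end{proof}

From now on, constants may depend on the fixed number $\rho$.

\begin{lemma}\label{lem:line}
Let $d=0$ and $X=0$, with $g$, $\eps$, $r$ arbitrary near the base point. Then $d'=0$, $X'=0$, $Z=1$, and
\[
\partial_Xd'=0,\qquad\partial_XZ=0,\qquad\partial_dZ=0,\qquad\partial_dd'=\rho^{-1}e^{-g\ell}.
\]
\end{lemma}

\begin{proof}
Suppose first that $d$ is arbitrary and $X=P^\perp XP^\perp$. Then $\sR$, $V$ and $\tR$ commute with $Q$. By \eqref{R0}, $Q^\perp\tR$ is analytic near $\zeta=0$ and does not contribute to $\Pi$. So $U=1$ on $\Gamma\Ran Q^\perp$, and $d'$ and $Z$ are determined by the block $Q\tR$. This block is the resolvent of
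\begin{equation}\label{block}
H_\sh-\tfrac d2\sigma_1+\tfrac12\sigma_3\,\phi\big(\sqrt{2g}\,\omega^{(1-\eps)/2}\one_{[\rho,1)}\big)+e_0,
\end{equation}
which depends on neither $X$ nor $r$.

If $d=0$, then $U$ and $\mathsf k$ commute with $\sigma_3$. This gives $d'=0$ and $Z=1$, and also $X'=0$ if $X=0$. Conjugating \eqref{block} with $\sigma_3$ shows that $Z$ is even in $d$. For real $g$ and $\eps$, first-order perturbation theory shows that the splitting of \eqref{block} is $d$ times the overlap $e^{-g\ell}$ of its two coherent ground states at $d=0$. This gives $\partial_dd'$, and analytic continuation covers complex $g$ and $\eps$.

It remains to treat variations $X=PXP^\perp+P^\perp XP$. Conjugation with $Q-Q^\perp$ reverses the sign of such an $X$ and leaves $d'$ and $Z$ unchanged. So the derivatives in these directions vanish too.
\end{proof}

\subsection{The Normal Form}\label{sec:normal}

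\begin{proof}[Proof of Theorem~\ref{thm:map}]
We substitute $g=(x+L)/\ell$ and $X=d\widehat X$. By Lemma~\ref{lem:line},
\begin{equation}\label{ab}
d'=d\,(e^{-x}+d\,\mathsf b),\qquad Z=1-d^2\mathsf a,
\end{equation}
and $\mathsf a$, $\mathsf b$ and $\widehat X'=X'/d'$ are analytic functions of $(x,d,\widehat X,r,\eps)$. This holds for $\widehat X$ in any fixed ball, provided the other variables are small.

\paragraph{Step 1: The irrelevant variables.}
For $x=d=\eps=0$ and $r=0$ we have $r'=0$ and $\widehat X'=\partial_dX'+(\partial_XX')\widehat X$. By Lemma~\ref{lem:contract} this affine map has a unique fixed point, which we call $X_*$. Let
\[
\cV=\{\,\|\widehat X-X_*\|<\|X_*\|+1,\ \|r\|<\delta_1\}.
\]
For small $\delta_1$ and $\delta_0\ll\delta_1$, Cauchy's estimates on a slightly larger set give
\[
\|\partial_{\widehat X}\widehat X'\|\le\tfrac13,\quad\|\partial_rr'\|\le\tfrac13,\quad\|\partial_r\widehat X'\|\le C',\quad\|\partial_{\widehat X}r'\|\le C'|d| .
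\]
Consequently $v'\in\cV$. In the norm $\|v\|=\|\widehat X-X_*\|+6C'\|r\|$ we have $\|\partial_vv'\|\le1/2$.

\paragraph{Step 2: Proof of (b).}
The initial state has $X=0$ and $\|r\|=O(\Delta)$, so $v_0\in\cV$. Suppose the claim holds for $n$. After multiplication by $\rho^{-n}$ and dilation, the interaction with the $n$-th shell is $V$ with $g=\alpha_nm_n^2\rho^{-n\eps}$. Lemma~\ref{lem:step} gives the claim for $n+1$.

\paragraph{Step 3: The second-order coefficients.}
Let $\mathsf a_*,\mathsf b_*$ be the values of $\mathsf a,\mathsf b$ at $x=d=\eps=0$, $v=0$. To prove \eqref{nf} it remains to show that
\begin{equation}\label{abstar}
\mathsf a_*=\tfrac12Le^{-2\gE},\qquad\mathsf b_*=0 .
\end{equation}
Apply (b) with $\eps=0$ and $\alpha_j=1$, fix $n$, and let $\Delta\to0$. By \eqref{ab},
\[
d_n=\Delta+\Delta^2\sum_{j<n}\mathsf b_j+O(\Delta^3),\qquad m_n=1-\Delta^2\sum_{j<n}\mathsf a_j+O(\Delta^3).
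\]
Here $\mathsf a_j,\mathsf b_j$ are evaluated along the orbit with $x=d=0$. They converge to $\mathsf a_*,\mathsf b_*$ by Step~1.

Let $E_\pm(\Delta)$ and $\psi_\pm$ be the lowest eigenvalues and normalized eigenvectors of $H^{\rho^n}$ in the two parity sectors. Then $\rho^nd_n=E_--E_+$ and $m_n=|\la\psi_+,\sigma_3\psi_-\ra|$. Conjugation with $\sigma_3$ gives $E_-(\Delta)=E_+(-\Delta)$. So $d_n$ has no quadratic term, and $\mathsf b_*=0$.

After the polaron transformation of all modes in $[\rho^n,1)$, the Hamiltonian is $H_{[\rho^n,\infty)}-\frac\Delta2\mathsf T$ up to a constant. Here $\mathsf T$ is a unitary that anticommutes with $\sigma_3$. Let $\bar R$ be the inverse of $H_{[\rho^n,\infty)}$ on the complement of its kernel, and let $\psi_\pm^0$ be the eigenvectors at $\Delta=0$. The first-order correction of $\psi_\pm$ is $\frac\Delta2\bar R\mathsf T\psi^0_\pm$. The normalization and the product of the two first-order corrections each contribute $-\frac14\Delta^2\|\bar R\mathsf T\psi_+^0\|^2$ to $m_n$. The second-order corrections contribute nothing, since $\sigma_3$ preserves the kernel. Hence
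\begin{gather*}
\sum_{j<n}\mathsf a_j=\tfrac12\|\bar R\mathsf T\psi^0_+\|^2=\tfrac12\int_0^\infty t\,\big(\Phi(t)-\Phi(\infty)\big)\,dt,\\
\Phi(t)=\exp\Big(-2\int_{\rho^n}^1\frac{1-e^{-\omega t}}{\omega}\,d\omega\Big).
\end{gather*}
We have $\Phi\le1$ and $\Phi(\infty)=\rho^{2n}$. For $t\ge\rho^{-n}$ we have $\Phi(t)-\Phi(\infty)\le C\rho^{2n}e^{-\rho^nt}$. For $1\le t\le\rho^{-n}$, the identity $\int_0^t(1-e^{-u})\,du/u=\log t+\gE+\int_t^\infty e^{-u}du/u$ gives
\[
\Phi(t)=e^{-2\gE}\,t^{-2}\big(1+O(\rho^nt)+O(e^{-t})\big).
\]
Thus $\sum_{j<n}\mathsf a_j=\frac12e^{-2\gE}nL+O(1)$, which proves \eqref{abstar}.
\end{proof}

\section{Proof of Theorem~\ref{thm:fp}: The Renormalization Flow}\label{sec:flow}

In this section $\alpha_n=\alpha$. Suppose that $|x|,|y|,\|v\|,\kappa=O(t)$ for a small $t$. Then \eqref{nf} and \eqref{T} give
\begin{equation}\label{kt}
x'=x+\kappa^2-y^2+O(t^3),\qquad y'=y-xy+O(t^3).
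\end{equation}
By Cauchy's estimates, the derivatives of the remainders with respect to $(x,y,v)$ are $O(t^2)$. On the whole domain of $\cR$ we have
\begin{equation}\label{vrec}
\|v'\|\le\tfrac12\|v\|+C_0\big(|x|+|y|+\kappa^2\big).
\end{equation}
A dot denotes the derivative with respect to $\alpha$. The constants $C_1\ge12C_0$ and $C_2$ below are fixed before $\Delta_0$.

\subsection{The Critical Orbit}

Let $|\alpha-1|\le3\Delta$ and $n_0=\lceil\log_2(1/\Delta)\rceil$. During the first $n_0$ steps, $v$ need not be small. By \eqref{nf}, each of these steps changes $x$ and $y$ by $O(\Delta^2)$. It changes $\dot x$ and $\dot y$ by $O(\Delta)$, while $\dot v$ stays bounded. With $o(1)$ referring to $\Delta\to0$, and for sufficiently large $C_1$ and $C_2$, we obtain at step $n_0$
\begin{equation}\label{start}
\begin{aligned}
x&=L(\alpha-1)+o(\Delta),&y&=(Le^{-\gE}+o(1))\Delta,&\|v\|&\le C_1y,\\
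\dot x&=L+o(1),&\dot y&=o(1),&\|\dot v\|&\le C_2\dot x .
\end{aligned}
\end{equation}
We introduce
\[
q=y-\kappa,\qquad p_\pm=x\pm\sqrt2\,q,\qquad k=p_-/y,
\]
and the strip and the cone
\begin{align*}
\cS&=\big\{\,0<y\le L\Delta,\ \ |k|\le1,\ \ p_+\ge-\kappa/100,\ \ \|v\|\le C_1y\,\big\},\\
\mathcal C&=\big\{\,\dot x>0,\ \ -\tfrac1{10}\le-\dot y/\dot x\le2,\ \ \|\dot v\|\le C_2\dot x\,\big\}.
\end{align*}
In $\cS$ we have $\kappa\le1.4\,y$ and $-0.51\,y\le x\le2.42\,y$. So \eqref{kt} applies with $t=y$, and it takes the form
\begin{equation}\label{ppm}
p_\pm'=p_\pm\mp\sqrt2\,y\,p_\pm+q^2+O(y^3).
\end{equation}

\begin{lemma}\label{lem:strip}
For $n\ge n_0$, let $A_n$ be the set of $\alpha\in[1-3\Delta,1+3\Delta]$ whose orbit lies in $\cS$ at the steps $n_0,\dots,n$. Then $A_n$ is a compact interval whose interior contains $A_{n+1}$. On $A_n$, the tangent vector $(\dot x_n,\dot y_n,\dot v_n)$ lies in $\mathcal C$, the function $k_n$ increases from $-1$ to $1$, and $\frac12\dot x_n\le y_n\dot k_n\le7\dot x_n$. An orbit can leave $\cS$ only by violating $|k|\le1$.
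\end{lemma}

\begin{proof}
We check that one step from $\cS$ preserves the other conditions. The bound on $v$ follows from \eqref{vrec}. If $y\ge3.5\kappa$, then $x\ge\sqrt2q-y\ge y/100$, so $y$ decreases. Since $4\kappa\le L\Delta$, the bound $y\le L\Delta$ persists. In the equation for $p_+$, the remainder is dominated by $\sqrt2\,y\kappa/100$ if $y\le10\kappa$, and by $q^2$ otherwise. So $p_+'\ge-\kappa/100$.

Points with $|k|=1$ leave $\cS$ on their own side. Indeed, if $p_-=y$, then
\[
p_-'-y'=q^2+\sqrt2y^2+xy+O(y^3)>0 .
\]
If $p_-=-y$, then $x=\sqrt2q-y$ and $0\le q\le y$, so
\[
p_-'+y'=q^2-\sqrt2qy-(\sqrt2-1)y^2+O(y^3)<0 .
\]

Next let the tangent vector lie in $\mathcal C$, and put $\theta=-\dot y/\dot x$. Differentiating \eqref{kt} gives $\dot x'=\dot x(1+O(y))$ and
\[
\theta'=\theta+y-x\theta-2y\theta^2+O(y^2).
\]
The increment is positive near $\theta=-1/10$ and negative near $\theta=2$. Also $\|\dot v'\|\le\frac12C_2\dot x+C\dot x\le C_2\dot x'$ for large $C_2$. So $\mathcal C$ is invariant.

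Finally, $y\dot k=\dot x\,(1+(k+\sqrt2)\theta)$. This gives the bounds on $\dot k$, also one step after $\cS$, because $k'=k+O(y)$. By \eqref{start} and $\kappa\le0.45\,y_{n_0}$, the lemma holds for $n=n_0$. If it holds for $n$, then $k_{n+1}$ increases on $A_n$ from below $-1$ to above $1$. This proves it for $n+1$.
\end{proof}

We choose $\alpha_c\in\bigcap_nA_n$. We shall see that $|A_n|\to0$, so $\alpha_c$ is unique. For $\alpha\ne\alpha_c$ close to $\alpha_c$, let $N=N(\alpha)$ be the last index with $\alpha\in A_N$. By Lemma~\ref{lem:strip}, $N\to\infty$ as $\alpha\to\alpha_c$, and
\begin{equation}\label{exit}
k_N(\alpha)=\operatorname{sign}(\alpha-\alpha_c)+O(y_N).
\end{equation}

\subsection{The Sub-Ohmic Flow}

In this subsection $\eps>0$. We first construct the fixed point. The equations $v'=v$ and $y'/y=1$ determine $v=O(|y|+\eps)$ and $x=O(y^2+|y|\eps)$ as analytic functions of $(y,\eps)$. The remaining equation $Z^2=e^{-\eps L}$ reads $y^2(1+O(|y|+\eps))=\kappa^2$. It has a solution $y_\eps=\kappa+O(\kappa^2)$. The fixed point is real because $\cR$ commutes with conjugation.

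By \eqref{kt}, the derivative at the fixed point has the following blocks with respect to $(x,y)$ and $v$:
\[
T_{11}=\begin{pmatrix}1&-2\kappa\\-\kappa&1\end{pmatrix}+O(\kappa^2),\qquad T_{12}=O(\kappa^2),\qquad T_{21}=O(1),\qquad\|T_{22}\|\le\tfrac12 .
\]
For $|z|\ge3/4$, a point $z$ is in the spectrum if and only if the Feshbach--Schur complement $T_{11}-z+T_{12}(z-T_{22})^{-1}T_{21}$ is singular. By Rouch\'e's theorem there are exactly two such points. They are simple and real, and they equal $1\pm\sqrt2\kappa+O(\kappa^2)$. The larger one is $\Lambda$. Its left eigenvector is $\varphi=(1,-\sqrt2,0)+O(\kappa)$, so $\varphi$ is comparable to $\dot x$ on the real vectors of $\mathcal C$.

\begin{prop}\label{prop:sub}
Put $\nu=L/\log\Lambda$. The orbit of $\alpha_c$ converges to the fixed point. As $\alpha\to\alpha_c$, we have $\rho^{-N}\asymp|\alpha-\alpha_c|^{-\nu}$ and $y_N\asymp1$. Moreover,
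\begin{align}
x_N\ge y_N/3,\quad y_N^2\le\tfrac34\kappa^2&\qquad\text{if }\alpha>\alpha_c,\label{ord}\\
x_N\le-y_N/5,\quad y_N^2\ge2\kappa^2&\qquad\text{if }\alpha<\alpha_c.\label{dis}
\end{align}
\end{prop}

\begin{proof}
\textit{Step 1: Orbits in $\cS$ stay near the fixed point.}
Let $(\bar x,\bar y,\bar v)$ be the difference between a point of $\cS$ and the fixed point, and put $\Theta=|\bar x|+|\bar y|+\|\bar v\|$. From \eqref{kt} and the bounds on the derivatives of the remainders,
\begin{gather*}
\bar x'=\bar x-(y+y_\eps)\bar y+O(y^2\Theta),\qquad\bar y'=\bar y-y\bar x+O(y^2\Theta),\\
\|\bar v'\|\le\tfrac12\|\bar v\|+C(|\bar x|+|\bar y|).
\end{gather*}
Put $\cQ=\bar x\bar y+y^2\|\bar v\|^2$. We bound the mixed term $Cy^2\|\bar v\|(|\bar x|+|\bar y|)$ by $\frac y4(\bar x^2+\bar y^2)+O(y^3)\|\bar v\|^2$ and obtain
\[
\cQ'-\cQ\ \le\ -\tfrac y2(\bar x^2+\bar y^2)-\tfrac{y^2}4\|\bar v\|^2\ \le\ -c_\eps\Theta^2\ \le\ -c_\eps|\cQ| .
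\]
So along an orbit, $\cQ_j$ decays geometrically while it is positive, and $|\cQ_j|$ grows geometrically once it is negative. Since $c_\eps\Theta_j^2\le\cQ_j-\cQ_{j+1}$, there is $\vartheta<1$ such that
\begin{equation}\label{Theta}
\Theta_j\le C_{\eps,\Delta}\big(\vartheta^j+\vartheta^{n-j}\big)\qquad(\alpha\in A_n,\ n_0\le j<n).
\end{equation}
In particular, the orbit of $\alpha_c$ converges to the fixed point.

\textit{Step 2: The exit time.}
Let $t_j\in\mathcal C$ be the tangent vector at step $j$. Then
\[
\varphi(t_{j+1})=\L\varphi(t_j)+O(\Theta_j)\,\varphi(t_j).
\]
The ratio $\varphi(t_{j+1})/\varphi(t_j)$ is bounded above and away from zero, and $\sum_{j<n}\Theta_j$ is bounded by \eqref{Theta}. Hence $\dot k_n\asymp\dot x_n\asymp\Lambda^n$, uniformly on $A_n$. It follows that $|A_n|\asymp\Lambda^{-n}$. At the fixed point $k=O(\kappa)$, so \eqref{exit} gives
\[
\Lambda^N|\alpha-\alpha_c|\asymp|k_N(\alpha)-k_N(\alpha_c)|\asymp1 .
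\]

\textit{Step 3: The exit point.}
By \eqref{Theta}, $p_+\le y/2$ at step $\lfloor N/2\rfloor$. This inequality persists in $\cS$. To see this, it suffices to consider points with $p_+=y/2+O(y^2)$. They satisfy $-0.18\,y\le q\le y$, and \eqref{ppm} shows that the increment of $p_+-y/2$ is
\[
q^2-\tfrac1{\sqrt2}\,qy+\big(\tfrac14-\tfrac1{\sqrt2}\big)y^2+O(y^3)<0 .
\]
At step $N$ we thus have $-0.014\,y\le p_+\le y/2$ and $p_-=\pm y+O(y^2)$. Recall that $x=(p_++p_-)/2$ and $q=(p_+-p_-)/\sqrt8$. The upper sign gives $x\ge0.49\,y$ and $1.17\,y\le\kappa\le1.4\,y$. The lower sign gives $x\le-0.24\,y$ and $0.46\,y\le\kappa\le0.66\,y$.
\end{proof}

Since $\log\Lambda=\sqrt2\kappa+O(\kappa^2)$, we have \eqref{nu}. This proves Theorem~\ref{thm:fp}, up to the identification of $\alpha_c$ and $\nu$ with the physical quantities. That identification is made in Section~\ref{sec:obs}.

\subsection{The Ohmic Flow}

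In this subsection $\eps=0$. The function $I=x^2-y^2$ is almost conserved. Indeed, \eqref{nf} and \eqref{T} give
\begin{equation}\label{I}
x-x'=y^2\big(1+O(\sn)\big),\qquad I'-I=O(y^2\sn^2).
\end{equation}

\begin{prop}\label{prop:ohm}
There is $b>0$ such that $\alpha_c$ and $b$ have the small-$\Delta$ asymptotics stated in Theorem~\ref{thm:ohm}, and the following holds.
\begin{itemize}
\item[(a)] For $\alpha\ge\alpha_c$ close to $\alpha_c$, the orbit is defined for all $n$, and $y_n\to0$. The limit of $x_n$ is $0$ if $\alpha=\alpha_c$, and it is $(Lb+o(1))\sqrt{\alpha-\alpha_c}$ as $\alpha\searrow\alpha_c$.
\item[(b)] For $\alpha<\alpha_c$ close to $\alpha_c$, there is a first index $N'$ with $x_{N'}\le-\Delta$. At this step $-x$ and $y$ both equal $\Delta+O(\Delta^2)$, and $\|v\|\le C_1y$. As $\alpha\nearrow\alpha_c$,
\[
LN'=\frac{\pi+o(1)}{b\sqrt{\alpha_c-\alpha}} .
\]
\end{itemize}
\end{prop}

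\begin{proof}
\textit{Step 1: The value of $I$ at the exit from $\cS$.}
In $\cS$ we now have $0.41\,y\le x\le2.42\,y$, so $0.4\le1/y'-1/y\le2.5$. Thus $y_n\asymp1/n$, and $\sum_{j\ge n}y_j^i\le Cy_n^{i-1}$ for $i=2,4$, where the sum extends over the steps in $\cS$. On the cone,
\[
\dot I=2x\dot x-2y\dot y\ge0.6\,y\dot x .
\]
By \eqref{I} and Cauchy's estimates, the derivative of $I'-I$ with respect to $(x,y,v)$ is $O(y^3)$. Hence $\dot I'=\dot I\,(1+O(y^2))$, and so
\begin{equation}\label{Idot}
\dot I_n=\dot I_j\,\big(1+O(y_j)\big)\qquad\text{on }A_n,\quad n_0\le j\le n .
\end{equation}
In particular $\dot I_n\asymp1$ on $A_n$. Since $I_n=O(y_n^2)$ there, $|A_n|\to0$. By \eqref{Idot} and the continuity of $\dot I_j$ for fixed $j$, the limit
\[
L^2b^2:=\lim_{n\to\infty}\dot I_n(\alpha_c)>0
\]
exists, and $\sup_{A_n}|\dot I_n-L^2b^2|\to0$.

On the critical orbit $x_n,y_n\to0$, so \eqref{I} gives $I_n(\alpha_c)=O(y_n^3)$. For $n=n_0$ this shows $x=y+O(y^2)$. With \eqref{start} and \eqref{Idot}, we get the asymptotics of $\alpha_c$ and $b$.

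By \eqref{exit}, $x_N/y_N=\sqrt2\pm1+o(1)$, with the sign of $\alpha-\alpha_c$. So $|I_N(\alpha)|\asymp N^{-2}$, whereas $|I_N(\alpha_c)|\le\mathrm{const}\cdot N^{-3}$. Integrating $\dot I_N$ from $\alpha_c$ to $\alpha$ yields
\begin{equation}\label{IN}
I_N(\alpha)=\big(L^2b^2+o(1)\big)(\alpha-\alpha_c).
\end{equation}

\textit{Step 2: $\alpha>\alpha_c$.}
As long as $y_j\le x_j$ for $j\ge N$, the bound $\|v_j\|\le C_1x_j$ persists by \eqref{vrec}. Then $x_j$ decreases and stays positive, and \eqref{I} gives $|I_{j+1}-I_j|\le Cx_N^2(x_j-x_{j+1})$. Hence $I_j=I_N+O(x_N^3)=(1+o(1))I_N>0$, and the inequality $y_j\le x_j$ holds for all $j\ge N$. Since $x_j\ge\sqrt{I_j}$, the sequence $y_j$ tends to zero geometrically. Therefore $\lim x_j^2=(1+o(1))I_N$, and \eqref{IN} proves (a).

\textit{Step 3: $\alpha<\alpha_c$.}
Put $D=\sqrt{-I_N}$. We claim that, from $n_0$ until $x_j$ has passed $-\Delta$,
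\begin{equation}\label{hyperb}
y_j^2=(x_j^2+D^2)\big(1+O(|x_j|+D)\big),\qquad\|v_j\|\le C_1y_j .
\end{equation}
For $j\le N$ this follows from $|I_j-I_N|\le C\sum_{i=j}^Ny_i^4\le Cy_j^3$. For $j>N$ we use induction. If \eqref{hyperb} holds before step $j$, then $\sn=O(y)$ at those steps and the bound on $v$ persists. Since $0<x_N\le D$, \eqref{I} gives
\[
|I_j-I_N|\le C\sum_{i=N}^{j-1}(x_i^2+D^2)(x_i-x_{i+1})\le C(|x_j|+D)^3 .
\]
This proves \eqref{hyperb}. Thus $x_j$ decreases by at least $D^2/2$ in each step, $N'$ exists, and the state at $N'$ is as claimed. By \eqref{I} and \eqref{hyperb},
\[
\int_{x_{j+1}}^{x_j}\frac{dx}{x^2+D^2}=1+O(y_j),\qquad\sum_{j=n_0}^{N'-1}y_j\le C\int_{-1}^1\frac{dx}{\sqrt{x^2+D^2}}=O\Big(\log\frac1D\Big).
\]
The points $x_{n_0}>0$ and $x_{N'}<0$ stay away from zero as $D\to0$. Summing over $j$ gives $N'=(\pi+o(1))/D$, and \eqref{IN} proves (b).
\end{proof}

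\section{Proofs of Section~\ref{sec:crit}: Critical Behavior}\label{sec:obs}

\subsection{Correlation Inequalities}

For a bounded real $f$ on $(0,1)$, let $G_f$, $\chi_f$ and $M_f$ be defined as in Section~\ref{sec:main}. The next lemma collects standard facts. Part (b) is the classical mean-field bound.

\begin{lemma}\label{lem:ising}
\begin{itemize}
\item[(a)] $G_f$, $\chi_f$ and $M_f$ are increasing functions of $f^2$. The limits defining them are monotone.
\item[(b)] Let $f^2\le f_1^2+f_2^2$ and $j=\frac12\int f_2^2\,d\omega/\omega$. If $j\chi_{f_1}<1$, then $\chi_f\le\chi_{f_1}/(1-j\chi_{f_1})$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that all form factors have an infrared cutoff. We recall the Feynman--Kac formula \cite{SD,Spohn,HHS2}. Let $\varsigma_t=\pm1$ be the stationary process that flips at rate $\Delta/2$, and let $\la\cdot\ra_T$ be the normalized expectation with weight
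\[
\exp\Big(\tfrac12\iint_{[-T,T]^2}J(t-t')\,\varsigma_t\varsigma_{t'}+h\int_{-T}^T\varsigma_t\Big),\qquad J(t)=\tfrac14\int f(\omega)^2e^{-\omega|t|}\,d\omega .
\]
Then $M_f(h)=\lim_T\la\varsigma_0\ra_T$, and $G_f(t)=\lim_T\la\varsigma_0\varsigma_t\ra_T$ at $h=0$. Discretizing time exhibits $\la\cdot\ra_T$ as a limit of ferromagnetic Ising models. By Griffiths' inequalities \cite{KS}, the correlations increase with $J$ and with $T$. This proves (a).

For $h=0$, Lebowitz' inequality \cite{Leb} states that
\[
\la\varsigma_a\varsigma_b\varsigma_c\varsigma_d\ra_T-\la\varsigma_a\varsigma_b\ra_T\la\varsigma_c\varsigma_d\ra_T\le\la\varsigma_a\varsigma_c\ra_T\la\varsigma_b\varsigma_d\ra_T+\la\varsigma_a\varsigma_d\ra_T\la\varsigma_b\varsigma_c\ra_T .
\]
Apply it to the interaction $J_1+\lambda J_2$, $0\le\lambda\le1$, and note that $\int J_2=j$. It shows that the Lipschitz function $\chi_T(\lambda)=\sup_a\int_{-T}^T\la\varsigma_a\varsigma_t\ra_T\,dt$ satisfies $\chi_T'\le j\chi_T^2$. Since $\chi_T(0)\le\chi_{f_1}$, integration and the limit $T\to\infty$ give (b).
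\end{proof}

\subsection{Observables in Terms of the Orbit}

For a stepped bath, let $G_n$ and $\chi_n$ be the correlation function and the susceptibility of the model with infrared cutoff $\rho^n$.

\begin{lemma}\label{lem:obs}
Suppose that the orbit \eqref{rec} is defined up to step $n$, and that $y_n\le L\Delta$.
\begin{itemize}
\item[(a)] For any stepped bath,
\[
G_n(t)\ge m_n^2\,e^{-d_n\rho^n|t|},\qquad2\,\frac{m_n^2\rho^{-n}}{d_n}\le\chi_n\le3\,\frac{m_n^2\rho^{-n}}{d_n}.
\]
\item[(b)] If $\alpha_j=\alpha$ for all $j$ and $|x_n|<\delta_0$, then $G(t)\le m_n^2(1+Cy_n)$ for $t\ge\rho^{-n}$. If moreover $1\le hm_n\rho^{-n}\le2/\rho$, then $m_n/2\le M(h)\le Cm_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Theorem~\ref{thm:map}(b) and omit the index $n$ on the state. The two lowest eigenvectors of $K$ are $\psi_\pm=\iota(1,\pm1)/\sqrt2$, with eigenvalues $\mp d/2$. We have $S\psi_+=\psi_-+X\psi_+$ and $PX\psi_+=0$. This gives the bound on $G_n$, and
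\[
\chi_n=2m_n^2\rho^{-n}\big(d^{-1}+\la X\psi_+,R(d/2)X\psi_+\ra\big).
\]
The last term lies between $0$ and $C\|X\|^2=O(d^2)$. This proves (a).

For (b), take a cutoff $\omega_0<\rho^n$. Up to a constant, $\rho^{-n}(H^{\omega_0}-h\sigma_3)$ is unitarily equivalent to
\[
\mathbf K=K+H_<+\tfrac12S\otimes\phi(\tilde f)-\tilde hS,\qquad\tilde h=hm_n\rho^{-n}.
\]
Here $H_<=H_{[\omega_0\rho^{-n},1)}$ and $\tilde f^2\le4\omega^s$. From $R(1)\le Cw^{-3/4}$ we get $K+1\ge cw^{3/4}$. For $0\le\tilde h\le2/\rho$, \eqref{field} and Young's inequality give
\[
\pm\big(\tfrac12S\otimes\phi(\tilde f)-\tilde hS\big)\le Cw^{1/4}(1+H_<)^{1/2}\le\tfrac c2w^{3/4}+H_<+C',
\]
because $\frac13+\frac12<1$. The trial vector $\psi_+\otimes\Omega$ shows that the ground state energy $\mathbf E$ of $\mathbf K$ is negative. So $w^{3/4}\le C(\mathbf K-\mathbf E+1)$, uniformly in $\omega_0$.

Let $\Psi$ be the ground state of $\mathbf K$. Then $\|w^{1/8}\Psi\|\le C$ and $\|w^{1/8}e^{-(\mathbf K-\mathbf E)/2}\|\le C$. It follows that
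\[
\|e^{-(\mathbf K-\mathbf E)/2}S\Psi\|\le1+C\|X\|,\qquad|\la\Psi,S\Psi\ra|\le C .
\]
Since $\|X\|=O(y_n)$ and $G$ decreases for $t>0$, these are the two upper bounds.

For the lower bound on $M(h)$ we may take $\omega_0=\rho^n$, by Lemma~\ref{lem:ising}(a). The trial vector $\iota(1,0)$ gives $\mathbf E\le-\tilde h$. Since $K\ge-d/2$, we get $\tilde h\la\Psi,S\Psi\ra\ge\tilde h-d/2\ge\tilde h/2$.
\end{proof}

\subsection{Comparison Baths}

The next proposition decides the phase of the model from a single point of its orbit. Part (b) avoids the crossover to large tunneling, where the renormalization map is not defined. The reason it works is that a stronger bath can keep $y$ constant, while $m_n$ continues to decay.

\begin{prop}\label{prop:control}
Suppose that at some step $N$ the orbit of the model satisfies $y_N\le L\Delta$, $|x_N|\le3y_N$, $\kappa\le2y_N$ and $\|v_N\|\le C_1y_N$.
\begin{itemize}
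\item[(a)] If $x_N\ge y_N/3$ and $y_N^2\le\frac34\kappa^2$, then $m\ge m_N/2$.
\item[(b)] If $x_N\le-y_N/5$ and $y_N^2\ge2\kappa^2$, then $\chi\le C(y_N)\,m_N^2\rho^{-N}$. The function $C(y)$ is bounded on compact subsets of $(0,L\Delta]$.
\end{itemize}
\end{prop}

\begin{proof}
We keep $\alpha_n=\alpha$ for $n<N$. For $n\ge N$ we choose $\alpha_n$ so that the first argument of $\cR$ in \eqref{rec} takes a prescribed value $\tilde x_n$. In this proof $y_n,v_n,m_n$ refer to the resulting stepped bath. Put $u_n=\ell\alpha m_n^2\rho^{-n\eps}$. Then
\begin{equation}\label{ratio}
u_N=x_N+L,\qquad\frac{\alpha_n}{\alpha}=\frac{\tilde x_n+L}{u_n}.
\end{equation}
As long as $|\tilde x_n|\le3y_N$ and $y_n\le y_N$, the bound $\|v_n\|\le C_1y_N$ persists by \eqref{vrec}. Then \eqref{nf} gives
\begin{equation}\label{ctrl}
\frac{y_{n+1}}{y_n}=e^{-\tilde x_n}+O(y_N^2),\qquad L\log\frac{u_{n+1}}{u_n}=\kappa^2-y_n^2\big(1+O(y_N)\big).
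\end{equation}

(a) Prescribe $\tilde x_n=x_N$ for all $n\ge N$. Then $y_{n+1}\le(1-y_N/4)\,y_n$, and $u_n$ increases. By \eqref{ratio}, $\alpha_n\le\alpha$ for all $n$. Since $\sum_{n\ge N}y_n^2\le4y_N$, we have $m_n\ge m_N/2$. By Lemmas~\ref{lem:ising}(a) and \ref{lem:obs}(a),
\[
G(t)\ge\limsup_{n\to\infty}m_n^2\,e^{-d_n\rho^n|t|}\ge m_N^2/4 .
\]

(b) By \eqref{ctrl} and the intermediate value theorem, we can choose $\tilde x_n\in[-y_N/5,y_N/5]$ such that $y_{n+1}=y_n=y_N$. Then $u_{n+1}\le u_n\exp(-y_N^2/(3L))$. In particular $u_n\le x_N+L\le\tilde x_n+L$, so $\alpha_n\ge\alpha$.

Let $f_1$ be the form factor of this stepped bath, cut off at $\rho^n$, and let $f_2=f\one_{(0,\rho^n)}$. Then $f^2\le f_1^2+f_2^2$ and $j=\alpha\rho^{ns}/s$. By Lemma~\ref{lem:obs}(a),
\[
j\chi_{f_1}\le\frac{3\,u_n}{s\,\ell\,d_N}.
\]
This is at most $1/2$ for some $n\le N+Cy_N^{-2}\log(1/y_N)$. For this $n$, Lemma~\ref{lem:ising}(b) and $m_n\le m_N$ give $\chi\le2\chi_{f_1}\le6m_N^2\rho^{-n}/d_N$.
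\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $\alpha$ be close to $\alpha_c$, and set $N=\infty$ if $\alpha=\alpha_c$. For $n\le N$ the variable $x_n$ is small, so \eqref{rec} gives
\begin{equation}\label{mn}
m_n^2=\frac{x_n+L}{\ell\alpha}\,\rho^{n\eps}\asymp\rho^{n\eps}.
\end{equation}
By Proposition~\ref{prop:sub}, $\rho^{-N}\asymp\xi$ and $y_N\asymp1$.

Given $1\le t\le\xi$, choose the largest $n\le N$ with $\rho^{-n}\le t$. Then $\rho^nt\asymp1$. Lemmas~\ref{lem:ising}(a) and \ref{lem:obs} give $G(t)\asymp m_n^2\asymp t^{-\eps}$.

If $\alpha>\alpha_c$, then \eqref{ord}, Proposition~\ref{prop:control}(a) and Lemma~\ref{lem:obs}(b) give
\[
m_N^2/4\le m^2\le G(t)\le Cm_N^2\qquad(t\ge\rho^{-N}).
\]
So $m^2\asymp\xi^{-\eps}$, and $G(t)\asymp\xi^{-\eps}$ for $t\ge\xi$.

If $\alpha<\alpha_c$, then \eqref{dis}, Proposition~\ref{prop:control}(b) and Lemma~\ref{lem:obs}(a) give $\chi\asymp m_N^2\rho^{-N}\asymp\xi^{1-\eps}$. Since $G$ decreases for $t>0$, we also have $G(t)\le\chi/(2t)$. This proves (b) and (c). Statement (a) follows for all $\alpha$ by Lemma~\ref{lem:ising}(a).

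Finally let $\alpha=\alpha_c$ and let $h$ be small. Take the first $n$ with $hm_n\rho^{-n}\ge1$. Then $hm_n\rho^{-n}\le2/\rho$, so \eqref{mn} gives $h\asymp\rho^{n(1-\eps/2)}$. By Lemma~\ref{lem:obs}(b), $M(h)\asymp m_n\asymp h^{\eps/(2-\eps)}$. This is (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ohm}]
For $\eps=0$ we have $\ell=L$, so $\alpha m_n^2=1+x_n/L$.

Let $\alpha\ge\alpha_c$ be close to $\alpha_c$. By Proposition~\ref{prop:ohm}(a), $m_n$ converges and $y_n\to0$. Lemmas~\ref{lem:ising}(a) and \ref{lem:obs}(a) give $G(t)\ge\lim m_n^2$ for every $t$. Lemma~\ref{lem:obs}(b) gives $m^2\le\lim m_n^2$. Hence
\[
\alpha m^2=1+L^{-1}\lim_{n\to\infty}x_n .
\]
This proves \eqref{kt2} and the identity at $\alpha_c$.

Let $\alpha<\alpha_c$ be close to $\alpha_c$. By Proposition~\ref{prop:ohm}(b), Proposition~\ref{prop:control}(b) applies at step $N'$, where $y_{N'}\asymp1$ and $m_{N'}\asymp1$. Together with Lemma~\ref{lem:obs}(a) it gives $\chi\asymp\rho^{-N'}$. So $\log\chi-LN'$ stays bounded as $\alpha\nearrow\alpha_c$, which proves \eqref{kt1}. The statements for all $\alpha$ follow from Lemma~\ref{lem:ising}(a).
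\end{proof}

\end{document}
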